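\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cube}{\{0,1\}}
\newcommand\tup[1]{\left\langle #1 \right\rangle}

\title{The Sharp Stability Rate in the Gibbard--Satterthwaite Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
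\maketitle

\begin{abstract}
The Gibbard--Satterthwaite theorem describes the voting rules that cannot be manipulated. We determine its sharp rate of stability for every fixed number $m\ge3$ of alternatives. If a rule $F$ on $n$ voters is at distance $\eps$ from the strategyproof rules, then its total manipulation power satisfies
\[
\sum_{i=1}^nM_i(F)\gtrsim m^{-11}\eps^2\log(e/\eps),
\]
and the fraction of manipulable profiles is $\gtrsim m^{-10}\eps^2\sqrt{\log(e/\eps)/n}$. Both bounds are attained, up to factors depending only on $m$, whenever $\eps$ is small and $n$ exceeds a constant multiple of $\log(e/\eps)$. For general rules, the published exponents of $\eps$ were $6$ for three alternatives (Friedgut, Kalai, Keller and Nisan) and $15$ for arbitrary $m$ with polynomial dependence on $m$ (Mossel and R\'acz). The proof applies covariance interpolation to functions that are only approximately increasing. This gives a structure theorem with linear error, and hypercontractivity then supplies the logarithm.
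\end{abstract}

\section{Introduction}\label{sec:intro}
Throughout, $n\ge1$ voters choose among $m\ge3$ alternatives. Let $\cL$ be the set of rankings (linear orders) of $[m]$. A \emph{voting rule} is a map $F:\cL^n\to[m]$, and the profile $x=(x_i,x_{-i})\in\cL^n$ is uniformly distributed. For nonempty $H\subseteq[m]$, let $\tp_H(\sigma)$ be the highest member of $H$ in the ranking $\sigma$. The notation $\lesssim$ hides only absolute constants.

\begin{definition}
A ranking $\sigma$ is a \emph{manipulation} for voter $i$ at $x$ if $x_i$ ranks $F(\sigma,x_{-i})$ strictly above $F(x)$. Let $N(x)$ be the number of voters who have a manipulation at $x$. The \emph{manipulation power} $M_i(F)$ is the probability that an independent uniform $\sigma$ is a manipulation for $i$ at $x$. The rule is \emph{strategyproof} if $N\equiv0$, and
\[
\eps(F):=\min\{\Prb[F(x)\ne G(x)]:\ G\text{ is strategyproof}\}.
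\]
\end{definition}

Gibbard~\cite{Gibbard} and Satterthwaite~\cite{Satterthwaite} showed that a strategyproof rule either is a dictatorship $\tp_H(x_i)$ or takes at most two values. The corresponding stability question asks how much manipulation is forced when $\eps(F)\ge\eps$. The first answer concerned three alternatives.

\begin{theorem}[Friedgut--Kalai--Keller--Nisan~\cite{FKKN}]\label{thm:FKKN}
Let $m=3$. If $F$ is at distance at least $\eps$ from every dictatorship and from every rule with at most two values, then $\sum_iM_i(F)\gtrsim\eps^6$.
\end{theorem}

For neutral rules, which treat the alternatives symmetrically, the same paper obtains $\eps^2$. Isaksson, Kindler and Mossel~\cite{IKM} proved $\Prb[N\ge1]\gtrsim\eps^2n^{-3}m^{-30}$ for neutral rules on $m\ge4$ alternatives that are $\eps$-far from the functions of one voter. Mossel and R\'acz~\cite{MR} removed neutrality and obtained
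\[
\Prb[N\ge1]\gtrsim\eps(F)^{15}n^{-67}m^{-166}.
\]
They pointed out that their bounds are not tight and that they did not expect their method to give tight ones.

\begin{problem}[Mossel--R\'acz~\cite{MR}; see also~\cite{FKKN,IKM}]\label{prob:tight}
Find the tight lower bounds on the manipulability of a rule with $\eps(F)\ge\eps$.
\end{problem}

We solve this problem for each fixed $m$, unless $\eps$ is exponentially small in $n$. The right exponent of $\eps$ is $2$, and there is a logarithmic correction.

\begin{theorem}\label{thm:main}
Every voting rule with $\eps(F)\ge\eps>0$ satisfies
\[
\sum_{i=1}^nM_i(F)\gtrsim\frac{\eps^2\log(e/\eps)}{m^{11}},
\qquad
\Prb[N\ge1]\gtrsim\frac{\eps^2}{m^{10}}\sqrt{\frac{\log(e/\eps)}{n}}.
\]
\end{theorem}

\begin{remark}
The exponent $6$ in Theorem~\ref{thm:FKKN} comes from a reduction that loses a square, followed by Keller's cubic version of Arrow's theorem~\cite{Keller}. Our proof does not use Arrow's theorem. The first inequality of Theorem~\ref{thm:main} also contains the extension of Theorem~\ref{thm:FKKN} to all $m$, with polynomial loss in $m$, that was conjectured in~\cite{FKKN}.
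\end{remark}

Both inequalities follow from one statement about approximate option sets. Exact option sets go back to Barber\`a and Peleg~\cite{BP}. A \emph{system of menus} assigns to each $i$ and $x_{-i}$ a nonempty set $H_i=H_i(x_{-i})\subseteq[m]$. Given $F$ and such a system, put
\[
w_i(x):=\1[F(x)\ne\tp_{H_i}(x_i)],\qquad h:=\sum_{i=1}^nw_i,\qquad\delta:=\E\sqrt h.
\]

\begin{theorem}\label{thm:menus}
If $\eps(F)\ge\eps>0$, then every system of menus satisfies
\[
\E h\gtrsim m^{-10}\eps^2\log(e/\eps),
\qquad
\E\sqrt h\gtrsim m^{-10}\eps^2\sqrt{\log(e/\eps)}.
\]
\end{theorem}

Our starting point is the method of Chang~\cite{Chang}, which is related to earlier work of Keller, Mossel and Sen~\cite{KMSen}. Chang writes the covariance of two increasing functions as an integral of noise correlations between their derivatives, and bounds each correlation from below using the nonnegativity of the derivatives. We encode rankings by independent utilities. The events $\{F=a\}$ then have derivatives of a prescribed sign except where some $w_i$ equals $1$, and the same interpolation controls their covariances up to an error proportional to $\delta$.

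This leads to a structure theorem whose error is linear in $\delta$. Let $x^{ba}\in\cube^n$ have $i$-th coordinate $1$ when voter $i$ ranks $b$ above $a$.

\begin{theorem}\label{thm:structure}
There is an absolute constant $C$ such that, for every rule and every system of menus, at least one of the following holds.
\begin{enumerate}
\item[(i)] There are a voter $i$ and a set $H$ with $\Prb[F(x)\ne\tp_H(x_i)]\le Cm^8\delta$.
\item[(ii)] There are an alternative $a$ and increasing functions $g_b:\cube^n\to\cube$, $b\ne a$, such that
\[
\Prb\bigl[\1[F(x)=b]\ne g_b(x^{ba})\bigr]\le Cm^7\delta\qquad\text{for every }b\ne a.
\]
\end{enumerate}
\end{theorem}

In case (ii), $a$ is a status quo, and every other alternative is elected when it wins a monotone contest against $a$. Two challengers that each succeed with probability $\eps$ succeed together with probability at least $\eps^2$, but only one of them can be elected. This explains the exponent $2$. The logarithm measures the boundary of the set where the conflict occurs. Rules of this form also give matching upper bounds.

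\begin{corollary}\label{cor:tight}
There are absolute constants $\eps_0,C_0>0$ with the following property. For $0<\eps\le\eps_0$ and $n\ge C_0\log(e/\eps)$, the minima of $\sum_iM_i(F)$ and of $\E N$ over all rules with $\eps(F)\ge\eps$ are $\Theta_m(\eps^2\log(e/\eps))$, and the minimum of $\Prb[N\ge1]$ is $\Theta_m\bigl(\eps^2\sqrt{\log(e/\eps)/n}\bigr)$.
\end{corollary}

\medskip
\noindent\emph{Organization.}
Section~\ref{sec:prelim} fixes notation, proves the interpolation inequality, and relates menus to manipulations. Section~\ref{sec:main} deduces Theorems~\ref{thm:main} and~\ref{thm:menus} from Theorem~\ref{thm:structure}, which is proved in Section~\ref{sec:structure}. Section~\ref{sec:remarks} gives the examples needed for Corollary~\ref{cor:tight} and states what remains open.

\section{Preliminaries}\label{sec:prelim}
Let $\Omega=\prod_j\Omega_j$ be a product of finitely many probability spaces, each of which is a finite linearly ordered set or the interval $[0,1]$. Write $\tup{f,g}=\E[fg]$ and $\|f\|=\|f\|_2$. Let $E_j$ average over coordinate $j$. The noise operator is
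\[
T_\rho:=\prod_j\bigl(\rho I+(1-\rho)E_j\bigr),\qquad0\le\rho\le1.
\]
The Efron--Stein decomposition is the orthogonal decomposition $f=\sum_\Lambda f^\Lambda$ over sets $\Lambda$ of coordinates in which $E_jf^\Lambda=0$ for $j\in\Lambda$ and $E_jf^\Lambda=f^\Lambda$ otherwise.

We quote three facts about the uniform measure on a Boolean cube.

\begin{fact}[Forward and reverse Bonami--Beckner inequalities~\cite{Borell,ODonnell}]\label{fact:BB}
For every $f$ we have $\|T_\rho f\|_2\le\|f\|_{1+\rho^2}$. If $f\ge0$, $q\le p<1$ and $\rho^2\le(1-p)/(1-q)$, then $\|T_\rho f\|_q\ge\|f\|_p$, where $\|\cdot\|_0$ is the geometric mean.
\end{fact}

\begin{fact}[Edge-isoperimetric inequality~\cite{Harper}]\label{fact:Harper}
A set $Z$ of measure $\mu>0$ has at least $|Z|\log_2(1/\mu)$ boundary edges.
\end{fact}

\begin{fact}[Khot--Minzer--Safra~\cite{KMSafra}, Pallavoor--Raskhodnikova--Waingarten~\cite{PRW}; see also~\cite{BKR}]\label{fact:directed}
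Let $f:\cube^n\to\cube$. Assign each edge along which $f$ decreases to one of its endpoints, and let $W(z)$ count the edges assigned to $z$. Then some increasing $g:\cube^n\to\cube$ satisfies $\Prb[f\ne g]\lesssim\E\sqrt W$.
\end{fact}

The next lemma is our form of covariance interpolation. Its proof joins the formula used in~\cite{Chang,KMSen} with a pointwise gradient bound, as in semigroup proofs of isoperimetry~\cite{Ledoux}. An approximate Harris inequality in terms of the number of violated edges was proved by shifting in~\cite{FKKN}.

\begin{lemma}\label{lem:interp}
Let $f,g:\Omega\to[0,1]$ and $v_j:\Omega\to\cube$ be measurable, and put $W=\sum_jv_j$. Suppose that $f(x)\le f(y)$ and $g(x)\le g(y)$ whenever $x,y$ differ only in coordinate $j$, $x_j<y_j$, and $v_j(x)=v_j(y)=0$. Then, for $0\le\rho\le1$,
\[
\tup{f,g}-\tup{T_\rho f,T_\rho g}\ge-2\pi\sqrt{1-\rho}\;\E\sqrt W.
\]
In particular, $\Cov(f,g)\ge-2\pi\E\sqrt W$.
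\end{lemma}

\begin{proof}
Fix $0<r<1$. Let $f_j,g_j,\bar v_j$ be obtained from $f,g,v_j$ by applying $T_r$ in all coordinates except $j$. In the $j$-th summand below, $y$ is $x$ with coordinate $j$ resampled, and $\partial f_j=f_j(x)-f_j(y)$. Since $\tup{T_rf,T_rg}=\tup{f,T_{r^2}g}$,
\begin{equation}\label{eq:derivative}
\frac{d}{dr}\tup{T_rf,T_rg}=2r\sum_j\tup{f_j,(I-E_j)g_j}=r\sum_j\E[\partial f_j\,\partial g_j].
\end{equation}
If $x_j<y_j$, then $f(x)-f(y)\le v_j(x)+v_j(y)$. Averaging gives $\partial f_j\le\bar v_j(x)+\bar v_j(y)$, and likewise for $g$. The product $\partial f_j\,\partial g_j$ is negative only if one of $f_j,g_j$ decreases along the pair. Hence
\[
\partial f_j\,\partial g_j\ge-\bigl(\bar v_j(x)+\bar v_j(y)\bigr)\bigl(|\partial f_j|+|\partial g_j|\bigr).
\]
The pair $(x,y)$ is exchangeable and $r\bar v_j\le T_rv_j$. Therefore~\eqref{eq:derivative} is at least
\begin{equation}\label{eq:negative}
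-2\,\E_x\sum_jT_rv_j(x)\bigl(\E_y|\partial f_j|+\E_y|\partial g_j|\bigr).
\end{equation}

Fix $x$, and obtain $Y$ from $x$ by resampling each coordinate independently with probability $1-r$. The coordinates of $Y$ are independent, and $\E[f(Y)\mid Y_j]$ is the value of $f_j$ at $x$ with $x_j$ replaced by $Y_j$. By Bessel's inequality,
\[
\frac14\ge\Var f(Y)\ge\sum_j\Var\,\E[f(Y)\mid Y_j]\ge r(1-r)\sum_j\E_y(\partial f_j)^2.
\]
For the last step, write the variance using two independent copies of $Y_j$ and keep only the event that exactly one copy is resampled. The same bound holds for $g$. By Jensen's inequality, $(\sum_j(T_rv_j)^2)^{1/2}\le T_r\sqrt W$. So Cauchy--Schwarz bounds~\eqref{eq:negative} from below by $-2\E\sqrt W/\sqrt{r(1-r)}$. Finally,
\[
\int_\rho^1\frac{dr}{\sqrt{r(1-r)}}=2\arcsin\sqrt{1-\rho}\le\pi\sqrt{1-\rho}.\qedhere
\]
\end{proof}

Taking $W=0$ gives Harris's inequality~\cite{Harris}. Taking $g=1-f$ gives the following forms of Talagrand's isoperimetric inequality~\cite{Talagrand}; compare~\cite{EKLM}.

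\begin{lemma}\label{lem:iso}
Let $f,v_j:\Omega\to\cube$ and $W=\sum_jv_j$. Suppose that $f(x)=f(y)$ whenever $x,y$ differ only in coordinate $j$ and $v_j(x)=v_j(y)=0$. Then $\Var f\le2\pi\E\sqrt W$. If $\Omega$ is a uniform Boolean cube and $0<\mu:=\E f\le1/e$, then also
\[
\E W\ge\mu\log(1/\mu),\qquad\E\sqrt W\gtrsim\mu\sqrt{\log(1/\mu)}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:interp} gives $\E f-\|T_\rho f\|^2\le2\pi\sqrt{1-\rho}\,\E\sqrt W$. The case $\rho=0$ is the first assertion. On the cube, Fact~\ref{fact:BB} gives $\|T_\rho f\|^2\le\mu^{2/(1+\rho^2)}\le\mu^{2-\rho}$, and we choose $1-\rho=1/\log(1/\mu)$. The bound on $\E W$ follows from Fact~\ref{fact:Harper}, because each boundary edge in direction $j$ has an endpoint with $v_j=1$.
\end{proof}

We return to voting rules. Write $f_A=\1[F\in A]$ and $f_a=f_{\{a\}}$. If $L_a(\sigma)$ is the set of alternatives that $\sigma$ ranks below $a$, then
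\begin{equation}\label{eq:top}
\tp_H(\sigma)=a\quad\Longleftrightarrow\quad a\in H\ \text{ and }\ H\setminus\{a\}\subseteq L_a(\sigma).
\end{equation}
We often generate $x$ from an $n\times m$ matrix $U$ of independent uniform variables in $[0,1]$. Voter $i$ ranks the alternatives $a$ by decreasing $U_{ia}$, with ties broken by label. Thus rows are voters and columns are alternatives, and functions of $x$ are also functions of $U$.

\begin{lemma}\label{lem:menus}
Every rule has a system of menus with $h=N$, and a system of menus with $\E h\le2m\sum_iM_i(F)$.
\end{lemma}

\begin{proof}
For the first system, let $H_i(x_{-i})$ be the range of $F(\cdot,x_{-i})$.

For the second, fix $i$ and $x_{-i}$. Let $p_d$ be the probability over $x_i$ that $F(x)=d$, and let $q_d$ be the probability that $x_i$ ranks $d$ strictly above $F(x)$. A uniform ranking is a manipulation with conditional probability $\sum_dp_dq_d$. Put $H_i=\{d:p_d\ge1/(2m)\}$, which is nonempty. Since $d$ is ranked first with probability $1/m$, we have $q_d\ge1/(2m)$ for $d\notin H_i$. If $w_i(x)=1$, then either $F(x)\notin H_i$ or some member of $H_i$ is ranked above $F(x)$. Hence
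\[
\E[w_i\mid x_{-i}]\le\sum_{d\notin H_i}p_d+\sum_{d\in H_i}q_d\le2m\sum_dp_dq_d.\qedhere
\]
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:menus}}\label{sec:main}
In this section we assume Theorem~\ref{thm:structure}. For distinct alternatives $a,b,c$, allow a voter to exchange the positions of $a$ and $b$ whenever $c$ does not lie between them. These moves partition $\cL^n$ into Boolean cubes, on each of which all the sets $L_c(x_i)$ are constant. Let $\cG$ be the $\sigma$-field generated by this partition.

Conditioning on $\cG$ erases each bit of $x^{ba}$ with probability $2/3$. Hypercontractivity of erasure channels was studied in~\cite{NW}. We need one case, in which the ratio of the exponents exceeds $2$.

\begin{lemma}\label{lem:erasure}
For every $g:\cube^n\to[0,\infty)$, we have $\bigl\|\E[g(x^{ba})\mid\cG]\bigr\|_9\le\|g\|_4$.
\end{lemma}

\begin{proof}
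The operator is a tensor power and $4\le9$, so by Minkowski's inequality it suffices to treat $n=1$. We must show
\[
\tfrac23(\E g)^9+\tfrac13\E g^9\le(\E g^4)^{9/4}.
\]
Normalize $g^4$ to take the values $1\pm y$, where $|y|\le1$. The reverse inequality in Fact~\ref{fact:BB}, with $p=1/4$, $q=0$ and $\rho^2=3/4$, gives
\[
(\E g)^9\le(\E g)^8=\|g^4\|_{1/4}^2\le1-\tfrac34y^2.
\]
Since $\binom{9/4}{2k}<0$ for $k\ge2$, the binomial series gives $\E g^9\le1+\frac{45}{32}y^2$. The left side of the required inequality is therefore at most $1-y^2/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:menus}]
Put $\ell=\log(e/\eps)$, so that $\ell\ge1$ and $\eps\ell\le1$. Since $\E h\ge\delta$, both assertions hold whenever $\delta\gtrsim m^{-10}\eps^2\ell$. In case (i) of Theorem~\ref{thm:structure} we have $\delta\gtrsim m^{-8}\eps$, which is enough. We may therefore assume case (ii), and also
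\[
\delta\le\eps^2\ell,\qquad\eta:=Cm^7\delta\le\frac{\eps}{2m}.
\]

For $d\ne a$, let $B_d=\{x:g_d(x^{da})=1\}$ and $\beta_d=\Prb[B_d]$. Choose distinct $b,c$ so that $\beta_b\ge\beta_c$ are the two largest of these numbers. The rule that elects $b$ on $B_b$ and $a$ elsewhere is strategyproof. It differs from $F$ only if $f_b\ne\1_{B_b}$ or $F\notin\{a,b\}$. Hence $\eps\le m(\beta_c+\eta)$, and $\beta_c\ge\eps/(2m)$.

Both $B_b$ and $B_c$ are decreasing in column $a$ of $U$ and increasing in all other columns. Harris's inequality and $f_bf_c=0$ give
\begin{equation}\label{eq:overlap}
\frac{\eps^2}{4m^2}\le\beta_b\beta_c\le\Prb[B_b\cap B_c]\le2\eta.
\end{equation}
In particular, $\delta\gtrsim m^{-9}\eps^2$. Let $K$ be a large absolute constant. If $\eps\ge m^{-K}$, then $\ell\lesssim m$ and we are done.

Assume now that $\eps<m^{-K}$, so that $m<\eps^{-1/K}$ and $\eps<3^{-K}$. Put $\gamma=\eps^{299/300}$. For large $K$,
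\begin{equation}\label{eq:small}
\eta\le Cm^7\eps^2\ell\le\gamma^2,\qquad\max(\beta_b,\beta_c)\le\frac{4m\eta}{\eps}\le\gamma.
\end{equation}
At each profile at least one of $b,c$ loses. The estimates~\eqref{eq:overlap} and~\eqref{eq:small} are symmetric in $b$ and $c$, so after possibly exchanging their names,
\begin{equation}\label{eq:loses}
\Prb[B_b\cap B_c\cap\{F\ne c\}]\ge\frac{\eps^2}{8m^2}.
\end{equation}

We show that at least half of this lower bound comes from cubes on which $c$ almost always wins. Define
\[
\mu:=\Prb[F\ne c\mid\cG],\qquad Z:=B_c\cap\{\mu>\gamma^{1/64}\}.
\]
The event $B_c$ is $\cG$-measurable, and $\E[\mu\1_{B_c}]\le\eta\le\gamma^2$. Thus $Z$ is $\cG$-measurable and $\Prb[Z]\le\gamma^{2-1/64}$. By H\"older's inequality and Lemma~\ref{lem:erasure},
\[
\Prb[B_b\cap Z]\le\bigl\|\Prb[B_b\mid\cG]\bigr\|_9\,\Prb[Z]^{8/9}\le\gamma^{\frac14+\frac{16}9-\frac1{72}}=\gamma^{145/72}\le\eps^{2.007}\le\frac{\eps^2}{16m^2},
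\]
again for large $K$. Subtracting this from~\eqref{eq:loses} gives
\begin{equation}\label{eq:spread}
\E\bigl[\mu\,\1[\mu\le\gamma^{1/64}]\bigr]=\Prb[F\ne c,\ \mu\le\gamma^{1/64}]\ge\frac{\eps^2}{16m^2}.
\end{equation}

By~\eqref{eq:top}, Lemma~\ref{lem:iso} applies on each cube of $\cG$ to $f=1-f_c$ and $v_i=w_i$. If $0<\mu\le\gamma^{1/64}$, then $\mu\le1/e$ and $\log(1/\mu)\gtrsim\ell$, so
\[
\E[h\mid\cG]\gtrsim\mu\ell,\qquad\E[\sqrt h\mid\cG]\gtrsim\mu\sqrt\ell.
\]
Averaging and using~\eqref{eq:spread} yields $\E h\gtrsim m^{-2}\eps^2\ell$ and $\E\sqrt h\gtrsim m^{-2}\eps^2\sqrt\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:menus} to the two systems in Lemma~\ref{lem:menus}, and use $\E\sqrt N\le\sqrt n\,\Prb[N\ge1]$.
\end{proof}

\section{Linear structure theorem}\label{sec:structure}
The proof of Theorem~\ref{thm:structure} rests on two local laws. First, resampling some columns of $U$ rarely switches the winner between two sets of alternatives whose columns are untouched. Second, unless $F$ is close to a dictatorship, the mixed difference of $f_a$ in two other columns almost always vanishes. A finite argument then shows that these laws leave room for only two outcomes.

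Fix $F$ and a system of menus. By enlarging $C$, we may assume $\delta<2^{-13}$. Note that $\E w_i\le\Prb[h\ge1]\le\delta$.

\begin{lemma}[First law]\label{lem:first}
Let $[m]=A_1\sqcup A_2\sqcup A_3$, and obtain $U'$ from $U$ by resampling the columns in $A_3$. Then
\[
\Prb[F(U)\in A_1,\ F(U')\in A_2]\le2\pi\sqrt m\,\delta.
\]
\end{lemma}

\begin{proof}
Condition on the columns outside $A_3$. Lowering the utility of $d\in A_3$ does not change $\tp_H$ when $\tp_H\notin A_3$. So Lemma~\ref{lem:interp} applies to $f_{A_1}$ and $f_{A_2}$, with the order reversed in every entry $(i,d)$ and with $v_{(i,d)}=w_i$. Here $W\le mh$. Since $f_{A_1}f_{A_2}=0$, the conditional covariance is minus the conditional probability of the stated event. Now average over the conditioning.
\end{proof}

For $S\subseteq[n]$, let $R_d^S$ average over the entries $U_{id}$ with $i\in S$, and let $R^S=\prod_dR_d^S$. These are commuting orthogonal projections. The next lemma lets us pass from utilities back to rankings. Its eigenvalue computation is the classical one for beta--binomial chains and their multinomial analogues; see~\cite{DKS}.

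\begin{lemma}\label{lem:ordinal}
Let $\emptyset\ne D\subseteq[m]$ and $T\subseteq[n]$. Put $R=\prod_{d\notin D}R_d^T$. Let $R^\circ$ be conditional expectation given the rows outside $T$ and the orders that the rows in $T$ induce on $D$. If $g$ depends on the rows in $T$ only through their rankings, then
\[
\|g-R^\circ g\|^2\le m\|g-Rg\|^2.
\]
\end{lemma}

\begin{proof}
Consider one row $u$ with ranking $\sigma$. On functions of $\sigma$, define the positive semidefinite operator $\Gamma\phi=\E[\E[\phi\mid u_D]\mid\sigma]$. It acts separately on each order of $D$, so fix this order and put $r=|D|$.

The utilities $u_D$ cut $[0,1]$ into intervals of lengths $p_0,\dots,p_r$, containing $J_0,\dots,J_r$ of the other utilities. Given $u_D$, the vector $J$ is multinomial with parameters $(m-r,p)$. Given $\sigma$, the vector $p$ is Dirichlet with parameters $J_s+1$. In particular, the range of $\Gamma$ consists of functions of $J$. Write $(t)_k$ and $t^{(k)}$ for falling and rising factorials. If $k_0+\dots+k_r=k$, the moment formulas for these two distributions give
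\[
\Gamma\prod_s(J_s)_{k_s}=\lambda_k\prod_s(J_s+1)^{(k_s)},\qquad\lambda_k=\frac{(m-r)_k}{(m+1)^{(k)}}.
\]
So $\Gamma$ is triangular with respect to the degree in $J$. It fixes the constants, and its other eigenvalues are at most $(m-1)/(m+1)$.

Consequently $\Gamma^{\otimes T}$ is the identity on functions of the orders on $D$ and has norm at most $(m-1)/(m+1)$ on their orthogonal complement. Fixing the rows outside $T$ and then averaging over them, we get
\[
\|g-Rg\|^2=\tup{g,(I-\Gamma^{\otimes T})g}\ge\frac2{m+1}\|g-R^\circ g\|^2.\qedhere
\]
\end{proof}

We next show that two disjoint groups of voters rarely interact through different rivals of $a$. This is an averaged version, for coalitions, of Barber\`a's argument with two pivotal voters~\cite{Barbera}.

\begin{lemma}\label{lem:split}
Let $a,b,c$ be distinct and let $[n]=S\sqcup T$. Then
\begin{align}
\|(I-R_b^S)(I-R_c^T)f_a\|^2&\lesssim m^2\delta,\label{eq:split1}\\
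\|(I-R^T)(I-R_b^S)(I-R_c^S)f_a\|^2&\lesssim m^4\delta.\label{eq:split2}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $\cL$ is partitioned into classes on which $\1[\tp_H\in A]$ is constant for every $H$. Applying Lemma~\ref{lem:iso} on each product of classes gives
\begin{equation}\label{eq:classes}
\bigl\|f_A-\E[f_A\mid\text{the classes of }x_1,\dots,x_n]\bigr\|^2\le2\pi\delta.
\end{equation}
We use this for two kinds of partition.

First let $V$ be the space of functions of $L_a(\sigma)$, and let $g\in V^{\otimes n}$ be the conditional expectation of $f_a$ given all the sets $L_a(x_i)$. By~\eqref{eq:top} and~\eqref{eq:classes}, $\|f_a-g\|^2\le2\pi\delta$.

Next let $Q_b$ be the projection on functions of one ranking that averages over the exchange of $a$ and $b$ when they are adjacent, and does nothing otherwise. Let $Q_b^S$ apply it to every voter in $S$, and define $Q_c^T$ in the same way. If $a,b\notin A$, then~\eqref{eq:classes} gives
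\[
\|(I-Q_b^S)f_A\|^2\le\|(I-Q_b^{[n]})f_A\|^2\le2\pi\delta.
\]
Similarly, $\|(I-Q_c^T)f_b\|^2\le2\pi\delta$. The projections $Q_b^S$ and $Q_c^T$ commute, and $f_a=1-f_b-f_{[m]\setminus\{a,b\}}$. The triangle inequality therefore gives
\begin{equation}\label{eq:square}
\|(I-Q_b^S)(I-Q_c^T)g\|^2\lesssim\delta.
\end{equation}

We now compare $Q_b$ with $R_b$ on $V$. Let $\tilde Q_b$ and $\tilde R_b$ be these one-voter operators followed by orthogonal projection onto $V$. Let $\Pi$ be the projection of $V$ onto functions of $L_a\setminus\{b\}$. For $\phi\in V$, put $\phi'=\phi(L_a\cup\{b\})-\phi(L_a\setminus\{b\})$. Given the ranking of $[m]\setminus\{b\}$, the alternative $b$ is adjacent to $a$ with probability $2/m$. Hence
\[
\tup{\phi,(I-\tilde Q_b)\phi}=\frac1{2m}\E[\phi'^2]\ge\frac2m\|(I-\Pi)\phi\|^2.
\]
Thus $0\preceq\tilde Q_b\preceq\Pi+(1-\frac2m)(I-\Pi)$. Also $\tilde R_b\succeq\Pi$, because $R_b$ fixes the range of $\Pi$. Tensor products preserve inequalities between positive semidefinite operators, so
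\[
I-\tilde Q_b^{\otimes S}\succeq\frac2m(I-\Pi^{\otimes S})\succeq\frac2m(I-\tilde R_b^{\otimes S})\succeq0.
\]
Tensoring this with the corresponding inequality for $c$ and $T$, and evaluating at $g$, gives
\[
\|(I-R_b^S)(I-R_c^T)g\|^2\le\frac{m^2}4\|(I-Q_b^S)(I-Q_c^T)g\|^2.
\]
Together with~\eqref{eq:square} and $\|f_a-g\|^2\lesssim\delta$, this proves~\eqref{eq:split1}.

For~\eqref{eq:split2}, put $\psi=(I-R_b^S)(I-R_c^S)f_a$. This function depends on the rows in $T$ only through their rankings. Every $d\ne a$ differs from at least one of $b,c$, so~\eqref{eq:split1} gives $\|(I-R_d^T)\psi\|^2\lesssim m^2\delta$. Lemma~\ref{lem:ordinal} with $D=\{a\}$ and the Efron--Stein decomposition now yield
\[
\|(I-R^T)\psi\|^2\le m\sum_{d\ne a}\|(I-R_d^T)\psi\|^2\lesssim m^4\delta.\qedhere
\]
\end{proof}

Let $U'$ be an independent copy of $U$. Let $\Delta_b^Sg$ be $g(U)$ minus the value obtained by replacing $U_{ib}$ with $U'_{ib}$ for all $i\in S$. We abbreviate $\Delta_b=\Delta_b^{[n]}$ and $\Delta_b^i=\Delta_b^{\{i\}}$. For $b\ne c$,
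\begin{equation}\label{eq:difference}
\|\Delta_b^S\Delta_c^Sg\|^2=4\|(I-R_b^S)(I-R_c^S)g\|^2.
\end{equation}
For a voter $i$, a fixed set $H$ and distinct $a,b,c$, put $\zeta_{abc}(H)=\Delta_b^i\Delta_c^i\1[\tp_H(x_i)=a]$. By~\eqref{eq:top}, this vanishes unless $a,b,c\in H$. In that case it almost surely equals
\begin{equation}\label{eq:zeta}
\prod_{d\in\{b,c\}}\bigl(\1[U_{id}<U_{ia}]-\1[U'_{id}<U_{ia}]\bigr)\prod_{d\in H\setminus\{a,b,c\}}\1[U_{id}<U_{ia}].
\end{equation}

\begin{lemma}\label{lem:dictator}
If $\Prb[|H_i|\ge3]>1/8$ for some voter $i$, then case \textup{(i)} of Theorem~\ref{thm:structure} holds.
\end{lemma}

\begin{proof}
Evaluate $\Delta_b^i\Delta_c^if_a$ twice, with the same data in row $i$ and independent copies of the other rows. Let $H,H'$ be the two resulting menus of voter $i$. They are independent of each other and of row $i$. The two values are integers, so by~\eqref{eq:split2} and~\eqref{eq:difference} they differ with probability $\lesssim m^4\delta$. They equal $\zeta_{abc}(H)$ and $\zeta_{abc}(H')$ unless $w_i=1$ at one of eight uniform profiles. Summing over triples,
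\begin{equation}\label{eq:triples}
\sum_{a,b,c}\Prb[\zeta_{abc}(H)\ne\zeta_{abc}(H')]\lesssim m^7\delta.
\end{equation}

Fix values $H\ne H'$ with $k:=|H|\ge\max(3,|H'|)$, and choose $a\in H\setminus H'$. For each of the $(k-1)(k-2)$ ordered pairs of distinct $b,c\in H\setminus\{a\}$, we have $\zeta_{abc}(H')=0$, while~\eqref{eq:zeta} gives
\[
\Prb[\zeta_{abc}(H)\ne0]=\int_0^1\bigl(2t(1-t)\bigr)^2t^{k-3}\,dt=\frac8{k(k+1)(k+2)}.
\]
Conditionally on such values, the sum in~\eqref{eq:triples} is therefore $\gtrsim1/m$. The same holds with $H$ and $H'$ exchanged. Hence $\Prb[H\ne H',\ |H|\ge3]\lesssim m^8\delta$. Since $\Prb[|H|\ge3]>1/8$, some fixed set $H_0$ satisfies $\Prb[H_i\ne H_0]\lesssim m^8\delta$. Finally,
\[
\Prb[F(x)\ne\tp_{H_0}(x_i)]\le\E w_i+\Prb[H_i\ne H_0].\qedhere
\]
\end{proof}

From now on we assume that
\begin{equation}\label{eq:nodictator}
\Prb[|H_i|\ge3]\le1/8\qquad\text{for every }i.
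\end{equation}
The next proof uses, in the spirit of Friedgut, Kalai and Naor~\cite{FKN}, that an integer-valued variable close to a sum of small independent symmetric terms must be close to zero.

\begin{lemma}[Second law]\label{lem:second}
Under~\eqref{eq:nodictator}, all distinct $a,b,c$ satisfy $\Prb[\Delta_b\Delta_cf_a\ne0]\lesssim m^4\delta$.
\end{lemma}

\begin{proof}
Put $X=\Delta_b\Delta_cf_a$ and $X_i=\Delta_b\Delta_c\E[f_a\mid x_i]$. The variables $X_i$ are independent and satisfy $|X_i|\le2$. They are symmetric, since exchanging $U_{ib}$ and $U'_{ib}$ changes the sign of $X_i$.

By~\eqref{eq:difference}, $\|X-\sum_iX_i\|^2=4\sum_\Lambda\|f_a^\Lambda\|^2$, where $\Lambda\subseteq[n]\times[m]$ runs over the sets that meet column $b$, column $c$, and at least two rows. For such a set, choose $(i,b),(j,c)\in\Lambda$, and take a uniformly random partition $[n]=S\sqcup T$. If $i\ne j$, the projection in~\eqref{eq:split1} fixes $f_a^\Lambda$ when $i\in S$ and $j\in T$. If $i=j$, choose another row $k$ meeting $\Lambda$; the projection in~\eqref{eq:split2} fixes $f_a^\Lambda$ when $i\in S$ and $k\in T$. In either case the event has probability $1/4$. Averaging Lemma~\ref{lem:split} over the partition gives
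\begin{equation}\label{eq:linear}
\Bigl\|X-\sum_iX_i\Bigr\|^2\lesssim m^4\delta.
\end{equation}

\begin{claim}\label{claim:large}
$\sum_i\Prb[|X_i|>1/4]\le256\delta$.
\end{claim}
Let $e_i(x_i)=\E[w_i\mid x_i]$, let $G_i=\{\sigma:e_i(\sigma)>1/32\}$, and put $\alpha_i=\Prb[x_i\in G_i]$. The difference $X_i$ involves four rankings of voter $i$, each uniformly distributed. Since $|\zeta_{abc}(H)|\le\1[|H|\ge3]$, assumption~\eqref{eq:nodictator} bounds $|X_i|$ by $1/8$ plus the sum of $e_i$ over these four rankings. Hence $\Prb[|X_i|>1/4]\le4\alpha_i$.

Suppose that a set $S$ of voters has $\alpha:=\sum_{i\in S}\alpha_i\le1/64$. The events
\[
\{w_i=1,\ x_i\in G_i,\ x_j\notin G_j\text{ for all }j\in S\setminus\{i\}\},\qquad i\in S,
\]
are disjoint subsets of $\{h\ge1\}$. By independence of the voters, the $i$-th event has probability at least $\alpha_i(1/32-\alpha)$. Thus $\alpha\le64\delta<1/128$. Markov's inequality gives $\alpha_i\le32\delta<1/128$ for every $i$. So if $\sum_{i=1}^n\alpha_i$ exceeded $1/64$, some partial sum would lie in $[1/128,1/64]$, which we have just excluded. We may therefore take $S=[n]$, and the claim follows.

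Now put $Y_i=X_i\1[|X_i|\le1/4]$ and $Y=\sum_iY_i$. The variables $X_i-Y_i$ are independent and centered, so~\eqref{eq:linear} and Claim~\ref{claim:large} give $\theta:=\|X-Y\|^2\lesssim m^4\delta$. For $|t|\le1/4$ we have $0\le\cos(2\pi t)\le1-8t^2$. Since $X$ is an integer and the $Y_i$ are independent and symmetric,
\[
1-2\pi^2\theta\le\E\cos(2\pi Y)=\prod_i\E\cos(2\pi Y_i)\le\exp(-8\E Y^2).
\]
If $\theta\le1/(4\pi^2)$, then $\E Y^2\lesssim\theta$, and hence $\Prb[X\ne0]\le\E X^2\lesssim\theta$. For larger $\theta$ the bound $\Prb[X\ne0]\lesssim\theta$ is trivial.
\end{proof}

The finite argument that combines the two laws is the following.

\begin{lemma}\label{lem:grid}
Suppose that $G:[3]^3\to[3]$ has the following properties for each $s\in[3]$.
\begin{enumerate}
\item[(a)] If $z,z'$ differ only in coordinate $s$ and $G(z)\ne G(z')$, then $s\in\{G(z),G(z')\}$.
\item[(b)] For each fixed $z_s$, all mixed differences of $\1[G=s]$ in the other two coordinates vanish.
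\end{enumerate}
Then $G$ takes at most two values.
\end{lemma}

\begin{proof}
Suppose that $G(y^s)=s$ for $s=1,2,3$. By (b), the restriction of $\1[G=s]$ to $z_s=y^s_s$ is a sum of two functions of one coordinate each. It is $\cube$-valued, so one of the two functions is constant. Hence there is $\tau(s)\ne s$ such that $G(z)=s$ whenever $z$ agrees with $y^s$ in coordinates $s$ and $\tau(s)$.

Let $z=(y^1_1,y^2_2,y^3_3)$ and $t=G(z)$. For $s\ne t$, changing coordinate $\tau(s)$ of $z$ to $y^s_{\tau(s)}$ changes the value from $t$ to $s$. By (a), $\tau(s)=t$. The two choices of $s\ne t$ thus give two points that differ only in coordinate $t$ and have distinct values, neither equal to $t$. This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Lemma~\ref{lem:dictator} we may assume~\eqref{eq:nodictator}. Choose $a$ with $\Prb[F=a]\ge1/m$ and fix $b\ne a$. Put $A_1=\{a\}$, $A_2=\{b\}$ and $A_3=[m]\setminus\{a,b\}$.

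Take independent copies $U^1,U^2,U^3$ of $U$. For $z\in[3]^3$, form a matrix by taking the columns in $A_s$ from $U^{z_s}$, and let $G(z)$ be the index of the block that contains its winner. By Lemma~\ref{lem:first} and a union bound, property (a) fails with probability $\lesssim\sqrt m\,\delta$. A mixed difference in (b) can be expanded by writing $f_{A_s}=\sum_{d\in A_s}f_d$ and replacing columns one at a time. This gives $m-2$ terms, each distributed as a variable in Lemma~\ref{lem:second}. So (b) fails with probability $\lesssim m^5\delta$. By Lemma~\ref{lem:grid},
\[
\Prb[G(1,1,1)=2,\ G(1,1,2)=3,\ G(3,3,3)=1]\lesssim m^5\delta.
\]
The third event is independent of the first two and has probability at least $1/m$. Lemma~\ref{lem:first} bounds the probability that $G(1,1,1)=2$ and $G(1,1,2)=1$. Therefore, if $R$ averages over the columns in $A_3$,
\[
\|f_b-Rf_b\|^2=\Prb[G(1,1,1)=2,\ G(1,1,2)\ne2]\lesssim m^6\delta.
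\]
Lemma~\ref{lem:ordinal} with $D=\{a,b\}$ and $T=[n]$ gives $\|f_b-\E[f_b\mid x^{ba}]\|^2\lesssim m^7\delta$.

It remains to make the approximation increasing. Write $x=(\omega,z)$, where now $z=x^{ba}$ and $\omega$ records each ranking up to exchanging $a$ and $b$. Then $\omega$ and $z$ are independent, and $z$ is uniform. For an independent copy $\omega'$ of $\omega$, the last estimate says that
\[
\Prb[f_b(\omega,z)\ne f_b(\omega',z)]\lesssim m^7\delta.
\]
With $\omega'$ fixed, changing $z_i$ from $0$ to $1$ enlarges $L_b(x_i)$. By~\eqref{eq:top}, an edge in direction $i$ along which $f_b(\omega',\cdot)$ decreases has an endpoint with $w_i=1$. Assign the edge to such an endpoint. Fact~\ref{fact:directed} then provides an increasing $g^{\omega'}$ with
\[
\Prb_z[f_b(\omega',z)\ne g^{\omega'}(z)]\lesssim\E_z\sqrt{h(\omega',z)}.
\]
Averaging over $\omega'$, we find a value of $\omega'$ for which $g_b=g^{\omega'}$ satisfies (ii).
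\end{proof}

\section{Concluding Remarks}\label{sec:remarks}
Equality in the Harris inequality of~\eqref{eq:overlap} holds when the two challengers are judged by disjoint sets of voters. Such rules show that Theorem~\ref{thm:main} cannot be improved in $\eps$ or $n$.

\begin{proposition}\label{prop:examples}
There are absolute constants $\eps_0,C_0>0$ such that the following holds. Let $0<\eps\le\eps_0$, $\ell=\log(e/\eps)$ and $n\ge C_0\ell$. Then some rule with $\eps(F)\ge\eps$ has $\E N\lesssim\eps^2\ell$, and some rule with $\eps(F)\ge\eps$ has $\Prb[N\ge1]\lesssim\eps^2\sqrt{\ell/n}$.
\end{proposition}

\begin{proof}
Fix distinct $a,b,c$ and two disjoint committees of $k$ voters. Let $B_b$ be the event that at least $s$ members of the first committee prefer $b$ to $a$. Let $B_c$ be the event that at least $s$ members of the second prefer $c$ to $a$. Elect $b$ on $B_b$, elect $c$ on $B_c\setminus B_b$, and elect $a$ otherwise. Both events have probability $\beta=\Prb[\xi\ge s]$, where $\xi\sim\mathrm{Bin}(k,1/2)$.

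Suppose that $2\eps\le\beta\le1/4$. Each of $a,b,c$ wins with probability at least $3\beta/4\ge\eps$, so $F$ is $\eps$-far from every rule with at most two values. Moreover, $a$ wins with probability at least $9/16$, whereas a dictatorship with $|H|\ge3$ elects $a$ with probability at most $1/3$. Hence $\eps(F)\ge\eps$.

A member of the second committee either has no effect or faces a monotone choice between $a$ and $c$, and so cannot manipulate. A member of the first committee can manipulate only if $B_c$ occurs and that member is pivotal for $B_b$.

For the first assertion take $k=s=\lfloor\log_2(1/(2\eps))\rfloor$. Then $2\eps\le\beta\le4\eps$ and $\E N\le k2^{1-k}\beta\lesssim\eps^2\ell$.

For the second take $k=\lfloor n/2\rfloor\ge400\ell$, and let $s$ be the largest integer with $\beta\ge2\eps$. Hoeffding's inequality gives $s\le k/2+\sqrt{k\ell}$. For $0\le j\le k/2+2\sqrt{k\ell}$,
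\[
\frac{\Prb[\xi=j+1]}{\Prb[\xi=j]}=\frac{k-j}{j+1}\ge1-10\sqrt{\ell/k}\ge\frac12.
\]
So each of the $\lfloor\sqrt{k/\ell}\rfloor$ values following $s$ has probability $\gtrsim\Prb[\xi\in\{s-1,s\}]$. Since $\Prb[\xi>s]<2\eps$, we get $\Prb[\xi\in\{s-1,s\}]\lesssim\eps\sqrt{\ell/k}$. In particular $\beta\lesssim\eps$, so $\beta\le1/4$ for small $\eps_0$. Finally,
\[
\Prb[N\ge1]\le\beta\,\Prb[\xi\in\{s-1,s\}]\lesssim\eps^2\sqrt{\ell/n}.\qedhere
\]
\end{proof}

Since $\sum_iM_i(F)\le\E N$, Corollary~\ref{cor:tight} follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:examples}.

Two parts of Problem~\ref{prob:tight} are not settled here. We have not determined the optimal dependence on $m$; our lower bounds lose a polynomial factor, while the upper bounds in Proposition~\ref{prop:examples} do not depend on $m$. Also, when $n<C_0\log(e/\eps)$, Theorem~\ref{thm:main} still holds, but we do not claim that it is tight.

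\end{document}
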